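# A short proof that Furstenberg measures are exact dimensional

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ledrappier and Lessa proved that the Furstenberg measure of a discrete random walk on $SL_d(\mathbb R)$, on the space of flags, is exact dimensional. We give a short proof from the theorems of Oseledets and Birkhoff and the differentiation of measures on the line. In a suitable random chart, the action on flags is affine and triangular. Two first-moment estimates for a likelihood ratio then give the contribution of each coordinate to the dimension. Discreteness is never used, so the theorem holds without it.

## 1. Introduction

Let $\mu$ be a probability measure on $G=SL_d(\mathbb R)$ with $\int\log\|g\|\,d\mu(g)<\infty$, and let $\chi_1\ge\dots\ge\chi_d$ be its Lyapunov exponents. Let $\mathcal F$ be the manifold of complete flags in $\mathbb R^d$, with a Riemannian distance. It has dimension $N=d(d-1)/2$.

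A probability measure $\nu$ is *exact dimensional*, with $\dim\nu=\delta$, if
$$\lim_{r\to0}\frac{\log\nu(B(z,r))}{\log r}=\delta\qquad\text{for $\nu$-almost every } z .$$
The *Furstenberg entropy* of a $\mu$-stationary measure $\nu$ is $h=\iint\log\frac{dg_*\nu}{d\nu}\,dg_*\nu\,d\mu(g)$.

**Theorem A.** *Suppose that $\chi_1>\dots>\chi_d$. Let $\nu$ be the stationary measure on $\mathcal F$ given by the law of the Oseledets flag (§2). Let $\lambda_1\le\dots\le\lambda_N$ be the numbers $\chi_j-\chi_i$, $j<i$. Then $\nu$ is exact dimensional, and there are $\gamma_1,\dots,\gamma_N\in[0,1]$ with*
$$\dim\nu=\sum_k\gamma_k,\qquad h=\sum_k\lambda_k\gamma_k .$$

The main theorem of Ledrappier and Lessa [LL1, Theorem 1.3] is the case in which $\mu$ is discrete and has a unique stationary measure, which must then be $\nu$.[^1] Section 7, which is not needed for Theorem A, extends exact dimensionality to partial flags and repeated exponents.

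[^1]: In [LL1], $\chi_1+\dots+\chi_j$ is the $\mu\otimes\nu$-average of $\log|\det(g|_{U_j})|$, where $U_j$ is the $j$-dimensional space of the flag. When $\nu$ is unique, this is the usual value. Indeed, if $\eta$ is the rotation-invariant probability on $\mathcal F$, the Cesàro averages of $\mu^{*n}*\eta$ tend to $\nu$, and $\int\log|\det(g|_{U_j})|\,d\eta=\log\|\wedge^jg\|+O(1)$.

### Previous results

The case $d=2$ is due to Hochman and Solomyak [HS], following Ledrappier [L]. Lessa [Le] treated conditional measures on one-dimensional fibres of $\mathcal F$. Rapaport [R] treated projective space for finitely supported $\mu$, building on Feng's theorem for affine iterated function systems [F].

The flag case was proved in [LL1]. It was extended to repeated exponents, still for countably supported $\mu$, in [LL2]. Both proofs first establish exact dimensionality along fibres with a single exponent. They then show that these dimensions add up, and this step uses countable support.

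More recently, Brown and Rodriguez Hertz [BRH] proved exact dimensionality of stationary measures with negative exponents for random $C^{1+\beta}$ diffeomorphisms. They use the Ledrappier–Young machinery [LY] and assume that $\mu$ is discrete with finite Shannon entropy. Mukherjee [Mu] allows non-discrete $\mu$ when all exponents of the derivative cocycle are equal and negative. That paper records the non-discrete case with several exponents as open for diffeomorphisms.

### What is new

The proof of Theorem A consists of three short lemmas.

- **Lemma 1** is one identity between triangular matrices. It replaces the admissible topologies, configuration spaces and bilipschitz estimates of [LL1, §§1.4, 3, 4.2].
- **Lemma 2** is one half of the classical argument on the line. Finiteness of entropy comes out as a by-product. We therefore do not need the mollification argument, the theory of mutual information, Maker's theorem, or a separate zero-entropy case [LL1, §§5–7].
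- **Lemma 3** is the main new step. Two applications of the Borel–Cantelli lemma replace both the counting argument [LL1, §8] and the slicing inequality imported from [LY, Lemma 11.3.1].

Lemma 3 compares densities instead of counting words, which is why $\mu$ need not be discrete. To my knowledge, Theorem A for general non-discrete $\mu$ is new when $d\ge3$. The question for general diffeomorphisms is not addressed here.

Several ideas are borrowed. Conditioning on the opposite flag, ordering the directions by $\chi_j-\chi_i$, and the approximation property (c) in §3 come from [LL1], following [LY, F, R]. The telescoping in Lemma 2 is that of [L, HS, Le]. Controlling likelihood ratios by their first moments is a standard device of information theory; see Algoet and Cover [AC].

## 2. Notation and standard tools

Let $\Omega=G^{\mathbb Z}$, with measure $\mathbb P=\mu^{\mathbb Z}$, coordinates $g_n$, and shift $T$, so that $g_n\circ T=g_{n+1}$. Put $\mathcal G_n=\sigma(g_m:m\le n)$.

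Statements about random objects hold almost surely, and $\sigma$-algebras are taken modulo null sets. Terms $o(n)$ may depend on $\omega\in\Omega$. A random function on $\mathbb R$ is called $\mathcal A$-measurable if it is $\mathcal A\otimes\text{Borel}$-measurable. Balls are closed.

Besides Birkhoff's theorem, we use the following three facts.

**(O) Oseledets' theorem** [V, Theorem 4.2], for the cocycle $g_0$ over $T^{-1}$. If the exponents are distinct, there is a measurable splitting into lines $\mathbb R^d=E_1\oplus\dots\oplus E_d$ such that $g_1(E_j\circ T)=E_j$ and
$$|g_{-n+1}\cdots g_0v|=e^{n\chi_j+o(n)},\qquad |(g_1\cdots g_n)^{-1}v|=e^{-n\chi_j+o(n)}\qquad(0\ne v\in E_j).$$
Moreover, $\sin\angle\big(E_j,\bigoplus_{i\ne j}E_i\big)\circ T^n=e^{o(n)}$.

The first growth rate shows that the spaces $E_j\oplus\dots\oplus E_d$ are $\mathcal G_0$-measurable. The second shows that the *Oseledets flag* $\xi=(E_1\oplus\dots\oplus E_j)_j$ is a function of $g_1,g_2,\dots$. Thus $\xi$ is independent of $\mathcal G_0$. Since $\xi=g_1(\xi\circ T)$, its law $\nu$ is stationary.

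**(D) Differentiation of measures** [Ma, Theorems 2.12, 2.17, 2.19]. Let $\alpha,\beta$ be Radon measures on $\mathbb R^m$. For $\beta$-almost every $s$, the ratio $\alpha(B(s,r))/\beta(B(s,r))$ has a finite limit as $r\to0$. This limit is the density of the absolutely continuous part of $\alpha$ with respect to $\beta$. Moreover, for $u>0$,
$$\beta\Big\{s:\sup_{r>0}\frac{\alpha(B(s,r))}{\beta(B(s,r))}>u\Big\}\le \frac{C_m\,\alpha(\mathbb R^m)}{u}.$$

**(BC) Borel–Cantelli.** If $Z_1,Z_2,\ldots\ge0$ have bounded expectations, then $Z_t\le e^{o(t)}$. Indeed, $\sum_t\mathbb P(Z_t>t^2)<\infty$.

## 3. Affine coordinates

**Lemma 1.** *We can write $\xi=\Psi(x)$, where $x=(x_1,\dots,x_N)$ is a random vector and $\Psi$ is a $\mathcal G_0$-measurable diffeomorphism from $\mathbb R^N$ onto an open subset of $\mathcal F$, in such a way that for $n\ge0$*
$$x=M_n\,(x\circ T^n)+c_n,\qquad |x\circ T^n|\le e^{o(n)}.\tag{1}$$
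*Here $M_n$ and $c_n$ are $\mathcal G_n$-measurable, and $M_n$ is an invertible lower triangular matrix. Both the $k$-th diagonal entry and the $k$-th column of $M_n$ have size $e^{-n\lambda_k+o(n)}$.*

*Proof.* Choose a $\mathcal G_0$-measurable orthogonal matrix $K$ whose columns $j,\dots,d$ span $E_j\oplus\dots\oplus E_d$, for each $j$. There is a unique lower unitriangular matrix $X$ with $KXe_j\in E_j$ for all $j$. For $j<d$ we have
$$|Xe_j|=1/\sin\angle(E_j,E_{j+1}\oplus\dots\oplus E_d).$$
Since $\det X=1$, (O) gives $\|(X\circ T^n)^{\pm1}\|=e^{o(n)}$.

Give the matrix position $(i,j)$, $i>j$, the *weight* $\chi_j-\chi_i$. List these positions in order of nondecreasing weight. This identifies the lower unitriangular matrices with $\mathbb R^N$. Let $x$ correspond to $X$, and let $\Psi(Y)$ be the flag spanned by the successive columns of $KY$. This is the standard chart of $\mathcal F$ rotated by $K$, and $\Psi(x)=\xi$.

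The matrix $L_n=K^{-1}g_1\cdots g_n\,(K\circ T^n)$ is $\mathcal G_n$-measurable. Since $g_1\cdots g_n(E_j\circ T^n)=E_j$, it is lower triangular, and it maps each column of $X\circ T^n$ to a multiple of the same column of $X$. Comparing diagonal entries gives
$$X=L_n\,(X\circ T^n)\,D_n^{-1},\qquad D_n=\text{the diagonal part of }L_n.\tag{2}$$

The map $Y\mapsto L_nYD_n^{-1}$ is an invertible affine map of the unitriangular matrices, so (2) has the form (1). Its linear part $M_n$ sends
$$e_ie_j^{\top}\longmapsto \frac{(L_ne_i)\,e_j^{\top}}{(D_n)_{jj}}.$$
The image has the entry $(D_n)_{ii}/(D_n)_{jj}$ at position $(i,j)$. Its other nonzero entries are at positions $(i',j)$ with $i'>i$, which have larger weight. So $M_n$ is lower triangular.

It remains to estimate sizes. By (2), $L_n^{-1}Xe_j=(X\circ T^n)e_j/(D_n)_{jj}$. The left side has norm $e^{-n\chi_j+o(n)}$ by (O), so $|(D_n)_{jj}|=e^{n\chi_j+o(n)}$. Also by (2), $L_ne_i=XD_n(X\circ T^n)^{-1}e_i$. The vector $(X\circ T^n)^{-1}e_i$ lies in the span of $e_i,\dots,e_d$, so $|L_ne_i|\le e^{n\chi_i+o(n)}$. These two estimates give the last assertion. ∎

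In §§4 and 5 we fix $k$ and write
$$y=x_k,\qquad\lambda=\lambda_k,\qquad \mathcal A_n=\mathcal G_n\vee\sigma(x_1,\dots,x_{k-1}).$$
The $\sigma$-algebras $\mathcal A_n$ increase with $n$. Lemma 1 has three consequences.

**(a)** $\mathcal A_n=T^{-n}\mathcal A_0$. Indeed, given $\mathcal G_n$, the first $k-1$ coordinates of $x$ and those of $x\circ T^n$ determine each other.

**(b)** $y=\phi_n(y\circ T^n)$ for an $\mathcal A_n$-measurable map $\phi_n(s)=a_ns+b_n$ with $|a_n|=e^{-n\lambda+o(n)}$. This is row $k$ of (1).

**(c)** There is an $\mathcal A_n$-measurable vector $\hat x_n$ with $|x-\hat x_n|\le e^{-n\lambda+o(n)}$. To obtain it, replace coordinates $k,\dots,N$ of $x\circ T^n$ by $0$ in (1), and use $\lambda_l\ge\lambda$ for $l\ge k$.

## 4. One coordinate

Let $\theta_n$ be the conditional law of $y$ given $\mathcal A_n$. It is a random probability measure on $\mathbb R$ whose support contains $y$. By (a), $\theta_j\circ T^m$ is the conditional law of $y\circ T^m$ given $\mathcal A_{m+j}$. So (b) gives
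$$\theta_{m+j}=(\phi_m)_*(\theta_j\circ T^m)\qquad(m,j\ge0).\tag{3}$$

**Lemma 2.** *We have $\theta_n\ll\theta_0$. Let $\ell_n=d\theta_n/d\theta_0$ and $\gamma_k=\mathbb E[\log\ell_1(y)]/\lambda$. Then $\gamma_k\in[0,1]$, and*
$$\ell_n(y)=e^{n\lambda\gamma_k+o(n)},\qquad \liminf_{r\to0}\frac{\log\theta_0(B(y,r))}{\log r}\ge\gamma_k .$$

*Proof.* For $r,\varepsilon>0$ put
$$f(\omega,r)=\log\frac{\theta_1(B(y,r))}{\theta_0(B(y,r))},\qquad f_\varepsilon(\omega)=\inf_{0<r<\varepsilon}f(\omega,r).$$
Given $\mathcal A_1$, the measures $\theta_0,\theta_1$ are fixed and $y$ has law $\theta_1$. Apply (D) with $\alpha=\theta_0$ and $\beta=\theta_1$. It shows that $f(\cdot,r)$ has a limit $f_0\in(-\infty,\infty]$ as $r\to0$, that $\mathbb Ee^{-f_0}\le1$, and that
$$\mathbb P\big(\inf_rf(\cdot,r)<-u\big)\le C_1e^{-u}.$$
So the $f_\varepsilon$ have a common integrable lower bound. By monotone convergence, $\mathbb Ef_\varepsilon\uparrow\kappa:=\mathbb Ef_0$ as $\varepsilon\downarrow0$. By Jensen's inequality, $\kappa\in[0,\infty]$.

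Telescoping and using (3), we get
$$\log\frac{\theta_n(B(y,r))}{\theta_0(B(y,r))}=\sum_{m=0}^{n-1}f\big(T^m\omega,\;r/|a_m|\big).\tag{4}$$
Take $r=e^{-n(\lambda+\varepsilon)}$. For large $n$, all the radii $r/|a_m|$ in (4) are less than $\varepsilon$. Since $\theta_n$ has mass one,
$$-\log\theta_0\big(B(y,e^{-n(\lambda+\varepsilon)})\big)\ge\sum_{m=0}^{n-1}f_\varepsilon\circ T^m .$$
Apply Birkhoff's theorem, use monotonicity in $r$, and let $\varepsilon\to0$. This gives
$$\liminf_{r\to0}\frac{\log\theta_0(B(y,r))}{\log r}\ge\frac\kappa\lambda .$$

The left side is at most $1$, by (D) with $\alpha$ equal to Lebesgue measure and $\beta=\theta_0$. Hence $\kappa\le\lambda$, and $f_0$ is finite and integrable. Finiteness of $f_0$ says that the absolutely continuous part of $\theta_0$ with respect to $\theta_1$ has positive density $\theta_1$-almost everywhere. Thus $\theta_1\ll\theta_0$, and (3) gives $\theta_{m+1}\ll\theta_m$ for all $m$.

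By (D), we may take $\ell_n$ to be the limit of the ratios of masses of balls, which is an $\mathcal A_n$-measurable function. Letting $r\to0$ in (4) gives $\log\ell_n(y)=\sum_{m<n}f_0\circ T^m$. In particular $\kappa=\lambda\gamma_k$, and Birkhoff's theorem finishes the proof. ∎

## 5. The contribution of one coordinate to the dimension

For $t\in\mathbb N$, partition $\mathbb R^N$ into a grid of half-open cubes of side $e^{-t}$. Each cube has $3^N$ *neighbours*, counting itself. Let $Q_t$ be the cube containing $x$. For $0\le l\le N$ put
$$P_l(t)=\mathbb P\big(x\in Q\mid\mathcal G_0,x_1,\dots,x_l\big)\Big|_{Q=Q_t}.$$
These numbers are almost surely positive.

**Lemma 3.** *The ratio $R_t=P_k(t)/P_{k-1}(t)$ satisfies $R_t=e^{t\gamma_k+o(t)}$.*

The idea is that $\log R_t$ measures the information that $Q_t$ gives about $y$. The cube reveals at least the position of $y$ to within $e^{-t}$. By (c), it reveals essentially no more than $\mathcal A_n$ does, for $n\approx t/\lambda$. Lemma 2 estimates both amounts.

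*Proof.* For each grid cube $Q$, let $\rho_Q\ge0$ be an $\mathcal A_0$-measurable function on $\mathbb R$ such that
$$\rho_Q(y)=\frac{\mathbb P(x\in Q\mid\mathcal A_0,y)}{\mathbb P(x\in Q\mid\mathcal A_0)},$$
with $\rho_Q=0$ when the denominator vanishes. Then $R_t=\rho_{Q_t}(y)$ and $\int\rho_Q\,d\theta_0\le1$. By Bayes' rule, the conditional law of $y$ given $\mathcal A_0$ and $Q_t$ is $\rho_{Q_t}\theta_0$.

*Lower bound.* This law is carried by the projection $I_t$ of $Q_t$ to the $k$-th coordinate. Therefore
$$\mathbb E\big[R_t^{-1}\mid\mathcal A_0,Q_t\big]=\theta_0\{\rho_{Q_t}>0\}\le\theta_0(I_t).$$
So $1/(R_t\,\theta_0(I_t))$ has expectation at most $1$. Since $I_t\subset B(y,e^{-t})$, (BC) and Lemma 2 give
$$R_t\ge\frac{e^{-o(t)}}{\theta_0(B(y,e^{-t}))}\ge e^{t\gamma_k-o(t)}.$$

*Upper bound.* Fix $0<\varepsilon<\lambda$ and put $n=\lceil t/(\lambda-\varepsilon)\rceil$. Let $F_t$ be the sum of $\rho_Q$ over the $3^N$ neighbours $Q$ of the cube containing $\hat x_n$. By (c), $Q_t$ is one of these neighbours for all large $t$, and then $R_t\le F_t(y)$.

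The functions $F_t$ and $\ell_n$ are $\mathcal A_n$-measurable, and the conditional law of $y$ given $\mathcal A_n$ is $\ell_n\theta_0$. Therefore
$$\mathbb E\Big[\frac{F_t(y)}{\ell_n(y)}\,\Big|\,\mathcal A_n\Big]=\int_{\{\ell_n>0\}}F_t\,d\theta_0\le3^N .$$
Now (BC) and Lemma 2 give
$$R_t\le e^{o(t)}\ell_n(y)=\exp\Big(\frac{\lambda}{\lambda-\varepsilon}\,t\gamma_k+o(t)\Big).$$
Let $\varepsilon\to0$ along a sequence. ∎

## 6. Proof of Theorem A

Let $\tau_0$ be the conditional law of $x$ given $\mathcal G_0$. Since $\Psi$ is $\mathcal G_0$-measurable and $\xi=\Psi(x)$ is independent of $\mathcal G_0$, we have $\Psi_*\tau_0=\nu$.

Put $\delta=\sum_k\gamma_k$. We have $P_0(t)=\tau_0(Q_t)$ and $P_N(t)=1$, so Lemma 3 gives
$$\tau_0(Q_t)=\prod_{k=1}^N\frac{P_{k-1}(t)}{P_k(t)}=e^{-t\delta+o(t)}.$$

To pass from cubes to balls, let $Q^*$ be the union of the neighbours of $Q$. Then
$$\mathbb E\Big[\frac{\tau_0(Q_t^*)}{\tau_0(Q_t)}\,\Big|\,\mathcal G_0\Big]\le\sum_Q\tau_0(Q^*)=3^N.$$
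By (BC), $\tau_0(Q_t^*)=e^{-t\delta+o(t)}$ as well. The sup-norm ball of radius $e^{-t}$ about $x$ lies between $Q_t$ and $Q_t^*$. Hence $\log\tau_0(B(x,r))/\log r\to\delta$ as $r\to0$.

The chart $\Psi$ is bilipschitz near $x$, so $\log\nu(B(\xi,r))/\log r\to\delta$ almost surely. As $\xi$ has law $\nu$, the measure $\nu$ is exact dimensional with dimension $\delta$.

For the entropy formula, let $\tau_1$ be the conditional law of $x$ given $\mathcal G_1$. Since $\xi\circ T$ is independent of $\mathcal G_1$, we have $\Psi_*\tau_1=(g_1)_*\nu$. Under $\tau_0$ and $\tau_1$, the conditional laws of the $k$-th coordinate given the earlier ones are the measures $\theta_0$ and $\theta_1$ of §4. Write $\ell_1^{(k)}$ for their relative density. Multiplying these conditional densities shows that $\tau_1\ll\tau_0$ and
$$\frac{d(g_1)_*\nu}{d\nu}(\xi)=\frac{d\tau_1}{d\tau_0}(x)=\prod_{k=1}^N\ell_1^{(k)}(x_k).$$
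Taking logarithms and expectations gives $h=\sum_k\lambda_k\gamma_k$. ∎

## 7. Complement: partial flags and repeated exponents

The same proof gives the exact dimensionality theorem of [LL2], again without countable support.

**Theorem B.** *Let $\mu$ be any probability measure on $SL_d(\mathbb R)$ with $\int\log\|g\|\,d\mu<\infty$. Let $S$ be a nonempty set of indices $q$ with $\chi_q>\chi_{q+1}$. Let $U_q$ be the sum of the Oseledets spaces with exponent at least $\chi_q$. Then the law of the partial flag $\xi=(U_q)_{q\in S}$ is exact dimensional.*

*Proof.* Statement (O) holds with subspaces in place of lines, uniformly over the unit vectors of each subspace. The coordinates $x_k$ will now be vectors. Only Lemmas 1 and 2 need changes.

*Coordinates.* Call the maximal intervals of indices on which $\chi_i$ is constant *small blocks*. Call the intervals into which $S$ cuts $\{1,\dots,d\}$ *large blocks*. Construct $K,X,L_n,D_n$ as in Lemma 1, with small blocks in place of entries.

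As there, (2) holds, $\|(X\circ T^n)^{\pm1}\|=e^{o(n)}$, and all singular values of the block of $D_n$ containing the index $i$ are $e^{n\chi_i+o(n)}$. From (2) and block triangularity,
$$|L_ne_i|\le e^{n\chi_i+o(n)},\qquad|e_j^\top L_n^{-1}|\le e^{-n\chi_j+o(n)}.$$

For a block lower triangular matrix $Z$, let $\bar Z$ be its large-block diagonal part. The map $Z\mapsto\bar Z$ is multiplicative. The matrix $Y=X\bar X^{-1}$ is large-block unitriangular, and its free entries are the standard coordinates of the partial flag $K^{-1}\xi$. By (2),
$$Y=L_n\,(Y\circ T^n)\,\bar L_n^{-1}.$$
The linear part of this affine relation sends $e_ie_j^\top$ to $(L_ne_i)(e_j^\top\bar L_n^{-1})$. This matrix has norm at most $e^{-n(\chi_j-\chi_i)+o(n)}$. It equals $D_ne_ie_j^\top D_n^{-1}$ plus entries of larger weight.

Let $\lambda_1<\lambda_2<\cdots$ be the distinct weights of the free entries of $Y$, and let $x_k$ be the vector of those with weight $\lambda_k$. Then (a), (b) and (c) hold, except that $a_n$ is now the linear map $Z\mapsto D_nZD_n^{-1}$ on these entries. It is a cocycle with $\|a_n^{-1}\|=e^{n\lambda+o(n)}$ and $\|a_1^{-1}\|\le\|g_1\|\|g_1^{-1}\|$. Put $w_p=\max(1,\|a_p^{-1}\|)$. By Kingman's subadditive theorem,
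$$\lambda=\lim_{p\to\infty}\tfrac1p\,\mathbb E\log w_p=\inf_p\tfrac1p\,\mathbb E\log w_p.$$

*Lemma 2.* The maps $\phi_n$ no longer send balls to balls, so we pass to a power of $T$, as in [LL2, Mu]. Fix $p\ge1$. Define $f$, $f_\varepsilon$, $f_0$ and $\kappa(p)=\mathbb Ef_0$ as before, with $\theta_p$ in place of $\theta_1$. Since $\phi_p^{-1}B(y,r)\subset B(y\circ T^p,w_pr)$, (3) gives
$$-\log\theta_0(B(y,r))\ge f(\omega,r)-\log\,(\theta_0\circ T^p)\big(B(y\circ T^p,w_pr)\big).$$
Iterate this $n$ times, starting from $r=\exp(-n(\mathbb E\log w_p+\varepsilon))$. By Birkhoff's theorem for the ergodic map $T^p$, all the radii are less than $\varepsilon$ when $n$ is large. The left side is then at least $\sum_{m<n}f_\varepsilon\circ T^{pm}$. As before, we conclude that
$$\liminf_{r\to0}\frac{\log\theta_0(B(y,r))}{\log r}\ge\frac{\kappa(p)}{\mathbb E\log w_p}.\tag{5}$$

By (D), the left side of (5) is at most the number of entries of $y$. Taking $p=1$ gives $\kappa(1)<\infty$, and hence $\theta_{m+1}\ll\theta_m$ as before. The chain rule for densities and (3) give
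$$\log\ell_n(y)=\sum_{m<n}\big(\log\ell_1(y)\big)\circ T^m.$$
Thus $\kappa(p)=p\kappa(1)$ and $\ell_n(y)=e^{n\kappa(1)+o(n)}$. Letting $p\to\infty$ in (5), we obtain both estimates of Lemma 2, with $\gamma_k=\kappa(1)/\lambda$.

Sections 5 and 6 now apply, with $N$ the dimension of the partial flag manifold and $k$ running over the distinct weights. The only change is that $I_t$ is a cube, contained in $B(y,\sqrt N e^{-t})$. ∎
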